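\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}\newcommand{\GG}{\mathbb G}\newcommand{\Sp}{\mathbb S}
\newcommand{\Ac}{\mathcal A}\newcommand{\Cc}{\mathcal C}\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}\newcommand{\Kc}{\mathcal K}\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}\newcommand{\Qc}{\mathcal Q}\newcommand{\Tc}{\mathcal T}
\newcommand{\Vc}{\mathcal V}\newcommand{\Zc}{\mathcal Z}
\renewcommand{\gg}{\mathfrak g}\newcommand{\hg}{\mathfrak h}\newcommand{\pg}{\mathfrak p}
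\newcommand{\vg}{\mathfrak v}\newcommand{\eg}{\mathfrak e}
\newcommand{\ie}{\mathrm i}\newcommand{\ee}{\mathrm e}\newcommand{\de}{\mathrm d}
\DeclareMathOperator{\Prim}{Prim}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\title[The orbit method in $K$-theory]
{The orbit method in $K$-theory and the Dixmier--Douady invariants of exponential Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an exponential Lie group $G$, we prove that the $K$-theory of any subquotient of $C^*(G)$ is the topological $K$-theory of the corresponding union of coadjoint orbits, compatibly with all six-term exact sequences. We then prove the conjecture of Raeburn and Rosenberg that every continuous-trace subquotient of $C^*(G)$ has zero Dixmier--Douady invariant, and we characterize these subquotients by means of the coadjoint action. For arbitrary connected, simply connected solvable Lie groups, we compute the $K$-theory of the simple ideal attached to a square-integrable factor representation. The class of a square-integrable irreducible representation in $K_0(C^*(G))\simeq\ZZ$ turns out to be the sign of the Pfaffian on its open orbit.
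\end{abstract}

\maketitle

\section{Introduction}

The orbit method describes the unitary dual of an exponential Lie group $G$ as a topological space: by the theorem of Leptin and Ludwig \cite{LL94}, the Kirillov--Bernat bijection $\gg^*/G\to\widehat G$ is a homeomorphism. The algebra $C^*(G)$ carries further information. The algebras of compact operators may be twisted over a Hausdorff part of $\widehat G$, and the different parts are attached to one another by extensions. These data are measured by Dixmier--Douady invariants and by $K$-theory, and they have mostly been computed for one family of groups at a time.

The simplest parts of the spectrum are its isolated points. For a connected, simply connected solvable Lie group they are the kernels of the square-integrable factor representations \cite{Gr80}. I.~Belti\c t\u a and D.~Belti\c t\u a \cite{BB21} showed that these representations come from open coadjoint quasi-orbits, and that the irreducible ones correspond to the simply connected open orbits. In this paper we pass from isolated points to arbitrary locally closed sets, and we ask what the coadjoint action says about the $C^*$-algebra lying over such a set.

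Let $G$ be exponential. The subquotients of $C^*(G)$ are indexed by the $G$-invariant locally closed sets $\Omega\subseteq\gg^*$, and we denote them by $C^*(G)(\Omega)$. Our first main result (Theorem~\ref{thmK}) is a system of isomorphisms
\begin{equation}\label{intro1}
K^*(\Omega)\simeq K_*\bigl(C^*(G)(\Omega)\bigr)
\end{equation}
that commutes with all six-term exact sequences. Thus every index map between subquotients of $C^*(G)$ is a boundary map in the topological $K$-theory of subsets of $\gg^*$. No regularity or homogeneity is required of $\Omega$. For $\Omega=\gg^*$ one recovers Connes' Thom isomorphism \cite{Co81}. The closest earlier result known to us concerns nilpotent groups and closed conic sets, and occurs in Mohsen's work on the index of hypoelliptic operators \cite{Mo22}.

Our second main result (Theorem~\ref{thmDD}) settles the following conjecture, which goes back to Raeburn and Rosenberg \cite{RR88}; see also \cite{Ro94}, \cite{LR96}, and the introduction of \cite{BBL17}.
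\begin{quote}
\emph{If $G$ is an exponential Lie group, then every continuous-trace subquotient of $C^*(G)$ has zero Dixmier--Douady invariant.}
\end{quote}
Lipsman and Rosenberg proved this for two-step nilpotent groups \cite[Thm.~3.4]{LR96}, and some families of nilpotent groups of higher step were treated in \cite{BBL17}. Triviality is also known for particular subquotients: those of special composition series for nilpotent and completely solvable groups (\cite{BBL17}, \cite{BB24}), and the ideal given by the flat generic orbits of a nilpotent group \cite{GK22}. Such results do not imply the conjecture, since a class in $H^3$ may vanish on each stratum of a space without being zero. As far as we know, the conjecture was open even for nilpotent groups of step three. We prove it in general, and we also determine which subquotients have continuous trace. As a consequence, the main theorem of \cite{BB24} extends to all exponential groups (Corollary~\ref{series}).

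For solvable groups that are not exponential, we obtain \eqref{intro1} for a restricted class of sets $\Omega$ (Proposition~\ref{solvable}). This class contains all open quasi-orbits, so it covers the representations studied in \cite{BB21}. We compute their contribution to $K$-theory in Theorem~\ref{thmsq}.

We use the standard deformation of $G$ to the vector group $\gg$. The idea of cutting a deformation algebra into pieces along a parametrization of the dual is taken from Higson's work on the Mackey analogy \cite{Hi08}. Here the pieces are single orbits, and the main step is to identify the piece over an orbit with the algebra of a tangent groupoid (Proposition~\ref{oneorbit}). For this we use a groupoid built from the limits of the conjugates of one polarization, which resembles the blow-up groupoid of \cite{Mo21}. Polarizations never have to be chosen continuously from one orbit to another.

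Section~\ref{sect2} collects the facts we need on coadjoint orbits and on the deformation. In Section~\ref{sect3} we prove \eqref{intro1}, and in Section~\ref{sect4} we prove the conjecture. Section~\ref{sect5} deals with square-integrable representations of solvable Lie groups, and Section~\ref{sect6} contains examples.

\subsection*{General notation}
Solvable Lie groups are assumed connected and simply connected. Such a group is \emph{exponential} if its exponential map is a diffeomorphism. We write $g\xi$ for the coadjoint action, $G(\xi)$ and $\gg(\xi)$ for the stabilizers, and $q\colon\gg^*\to\gg^*/G$ for the quotient map, which is open. We put $\omega_\xi(x,y):=\langle\xi,[x,y]\rangle$; these forms define the symplectic structures of the orbits. We fix a scalar product on $\gg$ and an orthonormal basis $(e_j)$. The symbol $\Kc$ denotes the compact operators on $\ell^2$, and $K^*(\Omega):=K_*(C_0(\Omega))$.

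\section{Preliminaries on coadjoint orbits and the deformation algebra}\label{sect2}

Unless stated otherwise, $G$ is an exponential Lie group.

\subsection{The orbit method}
A subalgebra $\hg\subseteq\gg$ is \emph{subordinate} to $\ell\in\gg^*$ if $\omega_\ell$ vanishes on $\hg\times\hg$. In that case $\chi_\ell(\exp x):=\ee^{\ie\langle\ell,x\rangle}$ is a character of the closed subgroup $H=\exp\hg$. We use the following known results; see \cite{Be72} for the first two.
\begin{enumerate}[{\rm(E1)}]
\item The group $G$ is type I. Its coadjoint stabilizers are connected. Its coadjoint orbits are locally closed, hence embedded submanifolds, and are diffeomorphic to Euclidean spaces. For every closed connected subgroup $H$, the space $G/H$ is diffeomorphic to a Euclidean space and $G\to G/H$ has a smooth section.
\item Every $\ell\in\gg^*$ has a \emph{Puk\'anszky polarization}, that is, a subordinate subalgebra $\pg\supseteq\gg(\ell)$ with $P\ell=\ell+\pg^\perp$. The representation $\pi_\Oc:=\Ind_P^G\chi_\ell$ is irreducible, and its class depends only on $\Oc=G\ell$.
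\item The map $\gg^*/G\to\widehat G$, $\Oc\mapsto\pi_\Oc$, is a homeomorphism \cite{LL94}.
\item If $\hg$ is subordinate to $\ell$, then $\Ind_H^G\chi_\ell$ is a direct integral of representations $\pi_\Oc$ with $\Oc\cap(\ell+\hg^\perp)\neq\emptyset$ \cite{Fu90}.
\end{enumerate}

Let $\Omega\subseteq\gg^*$ be invariant and locally closed. Then $q(\Omega)$ is locally closed and $q\colon\Omega\to q(\Omega)$ is open. If $A$ is a $C^*$-algebra with a continuous map $\Psi\colon\Prim A\to\gg^*/G$, we denote by $A(\Omega)$ the subquotient of $A$ with primitive spectrum $\Psi^{-1}(q(\Omega))$. Every relatively open invariant set $W\subseteq\Omega$ gives an exact sequence
\begin{equation}\label{ses}
0\to A(W)\to A(\Omega)\to A(\Omega\setminus W)\to0 .
\end{equation}
For $A=C_0(\gg^*)$ we get $A(\Omega)=C_0(\Omega)$. By (E3) the notation also applies to $A=C^*(G)$, and all subquotients of $C^*(G)$ arise in this way.

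\subsection{Transversals}
Let $\xi\in\gg^*$ and let $\vg$ be a linear complement of $\gg(\xi)$ in $\gg$. Then $\vg^\perp$ is a complement of the tangent space $\gg(\xi)^\perp$ of $G\xi$ at $\xi$. By a \emph{transversal} at $\xi$ we mean a closed ball $T$ in $\xi+\vg^\perp$, with centre $\xi$ and relative interior $T^\circ$, such that:
\begin{itemize}
\item $T\cap G\xi=\{\xi\}$, and $\omega_\eta$ is nondegenerate on $\vg$ for all $\eta\in T$;
\item for some open ball $V\subseteq\vg$ centred at $0$, the map
\begin{equation}\label{chart}
V\times T^\circ\to\gg^*,\qquad(x,\eta)\mapsto(\exp x)\eta,
\end{equation}
is a diffeomorphism onto an open set.
\end{itemize}
All sufficiently small balls have these properties, by (E1) and the inverse function theorem. Note that $GT'$ is open in $\gg^*$ whenever $T'$ is open in $T^\circ$.

\begin{lemma}\label{baire}
Every nonempty invariant locally closed set $F\subseteq\gg^*$ has a nonempty relatively open invariant subset $W$ such that $q(W)$ is homeomorphic to a subset of a Euclidean space.
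\end{lemma}

\begin{proof}
Take a transversal $T$ at a point of $F$ whose orbit has the largest dimension occurring in $F$, and put $T_F:=T^\circ\cap F$. This is a locally compact space, and $q\colon T_F\to q(F)$ is continuous and open. For $\eta\in T_F$ we have $\gg=\gg(\eta)\oplus\vg$, so $\eta$ is isolated in $G\eta\cap T^\circ$. Hence $T_F$ is the union of the sets
$$T_k:=\{\eta\in T_F\mid\text{no }\eta'\in G\eta\cap T^\circ\text{ satisfies }0<|\eta-\eta'|<1/k\},\qquad k\geq1.$$
If $\eta\in T_F\setminus T_k$, with $\eta'$ as in the formula, then every orbit passing close enough to $\eta$ meets $T^\circ$ close to $\eta'$. Thus $T_k$ is closed in $T_F$. By Baire's theorem, some $T_k$ contains a nonempty open subset $T'$ of $T_F$ of diameter less than $1/k$. The map $q$ is injective on $T'$, and we may take $W:=GT'$.
\end{proof}

\subsection{The deformation algebra}\label{deform}
In this subsection $G$ may be any solvable Lie group. Let
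$$\GG:=(\gg\times\{0\})\sqcup(G\times(0,1])$$
be the smooth bundle of groups over $[0,1]$ in which $(x,0)\mapsto(x,0)$, $(x,t)\mapsto(\exp tx,t)$ is a chart near $\gg\times\{0\}$. For exponential groups this chart is global. We identify the Lie algebra of the fibre $G_t$ with $(\gg,t[\cdot,\cdot])$ by means of the chart.

The algebra $\Ac:=C^*(\GG)$ is a separable $C[0,1]$-algebra. It has evaluation maps $\ev_t\colon\Ac\to C^*(G)$ for $t>0$ and $\ev_0\colon\Ac\to C_0(\gg^*)$, where $\xi\in\gg^*$ stands for the character $\ee^{\ie\langle\xi,\cdot\rangle}$ of $G_0=\gg$. The kernel of $\ev_0$ is $C_0((0,1],C^*(G))$. Differentiating left translations in the fibres, we obtain operators $L_j$ on $C_c^\infty(\GG)$ such that
\begin{equation}\label{Lj}
\pi(\ev_tL_jf)=t\,\de\pi(e_j)\pi(\ev_tf),\qquad(\ev_0L_jf)(\xi)=\ie\langle\xi,e_j\rangle(\ev_0f)(\xi)
\end{equation}
for every unitary representation $\pi$ of $G$.

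We also need the $C^*$-algebra $\Tc_d$ of the tangent groupoid of $\RR^d$. It is a $C[0,1]$-algebra with fibre $C_0(T^*\RR^d)$ at $0$, and it is the trivial field with fibre $\Kc(L^2(\RR^d))$ over $(0,1]$. The evaluations of $\Tc_d$ at $0$ and at $1$ both induce isomorphisms in $K$-theory. Indeed, the first one has contractible kernel, and the resulting map $K^0(T^*\RR^d)\to\ZZ$ is the analytic index, which is the Bott isomorphism \cite[\S II.5]{Co94}.

\section{$K$-theory of subquotients and the corresponding sets of coadjoint orbits}\label{sect3}

The following theorem is the basis for the rest of the paper.

\begin{theorem}\label{thmK}
Let $G$ be an exponential Lie group. For every invariant locally closed set $\Omega\subseteq\gg^*$ there is an isomorphism of $\ZZ/2$-graded groups
$$\kappa_\Omega\colon K^*(\Omega)\to K_*\bigl(C^*(G)(\Omega)\bigr).$$
If $W\subseteq\Omega$ is invariant and relatively open, then $\kappa_W$, $\kappa_\Omega$, $\kappa_{\Omega\setminus W}$ form an isomorphism between the six-term sequences of \eqref{ses} for $C_0(\gg^*)$ and for $C^*(G)$.
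\end{theorem}

For the proof, we first make $\Ac$ into an algebra over $\gg^*/G$, then compute its subquotient over one orbit, and finally assemble the orbits. The first two steps rely on an elementary inequality.

\begin{lemma}\label{ineq}
Let $\hg$ be subordinate to $\ell$ and let $\pi=\Ind_H^G\chi_\ell$. For $\xi\in\gg^*$ define a function on $G/H$ by $\delta_\xi(gH):=\dist(\xi,g(\ell+\hg^\perp))$. Then every smooth vector $v$ of $\pi$ satisfies
$$\|\delta_\xi v\|^2\leq\sum_j\|(\de\pi(e_j)-\ie\langle\xi,e_j\rangle)v\|^2 .$$
\end{lemma}

\begin{proof}
The vector $v$ is a smooth function on $G$ with $v(g\exp y)=\ee^{-\ie\langle\ell,y\rangle+r(y)}v(g)$ for $y\in\hg$, where $r$ is a real linear form given by the modular functions. For $x=\Ad(g)y$ we therefore have
$$\bigl((\de\pi(x)-\ie\langle\xi,x\rangle)v\bigr)(g)=\bigl(\ie\langle g\ell-\xi,x\rangle-r(y)\bigr)v(g).$$
If $|x|=1$, then, since $r(y)$ is real, the Cauchy--Schwarz inequality gives
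$$\langle g\ell-\xi,x\rangle^2|v(g)|^2\leq\sum_j\bigl|\bigl((\de\pi(e_j)-\ie\langle\xi,e_j\rangle)v\bigr)(g)\bigr|^2 .$$
The supremum of $|\langle g\ell-\xi,x\rangle|$ over the unit vectors $x\in\Ad(g)\hg$ is $\delta_\xi(gH)$. It remains to integrate over $G/H$.
\end{proof}

As a set, $\Prim\Ac=\gg^*\sqcup(\widehat G\times(0,1])$. We define
$$\Psi\colon\Prim\Ac\to\gg^*/G,\qquad\Psi(\xi):=G\xi,\qquad\Psi(\pi_\Oc,t):=t\Oc .$$

\begin{lemma}\label{cont}
The map $\Psi$ is continuous.
\end{lemma}

\begin{proof}
Its restriction to the closed set $\gg^*$ is continuous, and so is its restriction to the open set $\widehat G\times(0,1]$, by (E3). It thus suffices to show that if a sequence $(\pi_{\Oc_k},t_k)$ converges to $\xi\in\gg^*$, then $\dist(\xi,t_k\Oc_k)\to0$.

Otherwise we may assume that $\dist(\xi,t_k\Oc_k)\geq\delta>0$ for all $k$. Choose $f\in C_c^\infty(\GG)$ with $(\ev_0f)(\xi)=1$, and put
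$$f_j:=L_jf-\ie\langle\xi,e_j\rangle f,\qquad b:=\sum_jf_j^*f_j-\delta^2f^*f\in\Ac .$$
Realize $\pi_{\Oc_k}$ by a Puk\'anszky polarization $\pg$ at $\ell\in\Oc_k$. All the affine spaces $g(\ell+\pg^\perp)$ lie in $\Oc_k$, so Lemma~\ref{ineq} at the point $\xi/t_k$, together with \eqref{Lj}, shows that $\pi_{\Oc_k}(\ev_{t_k}b)\geq0$. The negative part of $b$ is then annihilated by every term of the sequence, hence also by its limit $\xi$. This is impossible, since $(\ev_0b)(\xi)=-\delta^2$.
\end{proof}

The subquotients $\Ac(\Omega)$ are now defined. They are $C[0,1]$-algebras, and evaluation gives surjections
\begin{equation}\label{zigzag}
C_0(\Omega)\xleftarrow{\ \ev_0\ }\Ac(\Omega)\xrightarrow{\ \ev_1\ }C^*(G)(\Omega)
\end{equation}
that are compatible with the sequences \eqref{ses}.

\begin{proposition}\label{oneorbit}
If $\Oc$ is a coadjoint orbit of dimension $2d$, then $\Ac(\Oc)\simeq\Tc_d$ as $C[0,1]$-algebras.
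\end{proposition}

\begin{proof}
Fix $\ell\in\Oc$ and a Puk\'anszky polarization $\pg$ at $\ell$. Put $\partial\Oc:=\overline\Oc\setminus\Oc$, which is a closed invariant set.

\emph{Step 1: limits of polarizations.}
Let $M$ be the $G$-orbit of $\sigma_0:=\ell+\pg^\perp$ in the manifold of $d$-dimensional affine subspaces of $\gg^*$, and let $\Sigma$ be the closure of $M$. Every $\sigma\in\Sigma$ is contained in $\overline\Oc$ and has the form $\eta+\pg_\sigma^\perp$, where $\pg_\sigma$ is a subalgebra subordinate to $\eta$, because these are closed conditions. For $x\in\pg_\sigma$ we may write $\langle\sigma,x\rangle:=\langle\eta,x\rangle$.

By (E1) and (E2), the map $\Oc\to G/P$, $g\ell\mapsto gP$, is continuous, and its fibre over $gP$ is $g\sigma_0$. Suppose that $g_k\sigma_0\to\sigma$ and that $\sigma$ contains a point $g\ell$ of $\Oc$. Then $g\ell$ is a limit of points of $g_k\sigma_0$, so $g_kP\to gP$ and $\sigma=g\sigma_0$. This proves that $G/P\to M$ is a homeomorphism and that
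\begin{equation}\label{boundary}
\Sigma\setminus M=\{\sigma\in\Sigma\mid\sigma\subseteq\partial\Oc\}.
\end{equation}
In particular, $M\simeq\RR^d$ is open in $\Sigma$.

\emph{Step 2: a twisted groupoid.}
Use the global chart to write $\GG=\gg\times[0,1]$, and let $(x,t)$ act on $\Sigma$ by $\exp tx$. The action groupoid $\Gc$ has arrows $(x,t,\sigma)$ from $(t,\sigma)$ to $(t,(\exp tx)\sigma)$. The set
$$\Pc:=\{(x,t,\sigma)\mid x\in\pg_\sigma\}$$
is a closed normal bundle of isotropy subgroups $P_{t,\sigma}\subseteq G_t$. As a space it is a vector bundle over $[0,1]\times\Sigma$. Hence $\Hc:=\Gc/\Pc$ is a second countable locally compact Hausdorff groupoid, and $\Gc\to\Hc$ is open. The source fibres of $\Hc$ are the manifolds $G_t/P_{t,\sigma}$. The Euclidean volumes of the spaces $\gg/\pg_\sigma$ extend by right translation to a continuous Haar system on these fibres.

The function $\chi(x,t,\sigma):=\ee^{\ie\langle\sigma,x\rangle}$ is a continuous character of $\Pc$, invariant under conjugation by $\Gc$. It defines a twist over $\Hc$, whose line bundle has as sections the functions $F$ on $\Gc$ with $F(\gamma p)=\chi(p)^{-1}F(\gamma)$ for $p\in\Pc$. Let $\Cc$ be the reduced $C^*$-algebra of this twist, and let $\Cc_M$ be its ideal over $[0,1]\times M$.

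The groupoid $\Hc$ is amenable. Indeed, each $G_t$ is amenable, a compactly supported Reiter function on one fibre of $\GG$ extends to the nearby fibres, and these extensions can be patched by a partition of unity on $[0,1]$. Pushing them forward along $G_t\to G_t/P_{t,\sigma}$ does not increase $L^1$-distances, and gives Reiter functions for $\Hc$. For twists over amenable groupoids the full and reduced algebras coincide, so restriction to a closed invariant set of units gives an exact sequence of reduced algebras \cite{SW13}. Consequently, an element of $\Cc$ belongs to $\Cc_M$ if it is annihilated by the regular representations at all units $(t,\sigma)$ with $\sigma\notin M$.

\emph{Step 3: a homomorphism $\Ac\to\Cc$.}
The regular representation of $\Cc$ at $(t,\sigma)$ acts on the Hilbert space of $\rho_{t,\sigma}:=\Ind_{P_{t,\sigma}}^{G_t}\chi$. We regard $\Cc$ as an algebra of bounded families of operators on these spaces. Functions on $\Sigma$ act on the same spaces by multiplication, through the range map. Put
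$$\Phi(a):=(\rho_{t,\sigma}(\ev_ta))_{t,\sigma}\qquad(a\in\Ac).$$
The Jacobian of left translation by $g\in G_t$, at a point of a source fibre with range $(t,\sigma')$, is that of $\Ad(g)\colon\gg/\pg_{\sigma'}\to\gg/\pg_{g\sigma'}$. It is thus a continuous positive function on $\Gc$. Hence, for $f\in C_c^\infty(\GG)$, the family $\Phi(f)$ is convolution by a continuous section over $\Hc$, obtained by multiplying $f$ by a continuous positive function and integrating against $\chi$ over the cosets of $\Pc$. After multiplication by $\varphi\in C_c(\Sigma)$ this section has compact support, so $\varphi\Phi(f)\in\Cc$.

The function $\delta(\sigma):=\dist(0,\sigma)$ is continuous and proper on $\Sigma$. Lemma~\ref{ineq}, applied to the groups $G_t$ with $\xi=0$, gives $\|\delta\Phi(f)\|^2\leq\sum_j\|L_jf\|^2$. If $0\leq\varphi\leq1$ and $\varphi=1$ on $\{\delta\leq R\}$, it follows that $\|(1-\varphi)\Phi(f)\|=O(1/R)$. Therefore $\Phi(\Ac)\subseteq\Cc$.

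Now let $U:=\gg^*\setminus\partial\Oc$ and $a\in\Ac(U)$, and let $\sigma=\eta+\pg_\sigma^\perp\in\Sigma\setminus M$. For $t>0$, the representation $\rho_{t,\sigma}$ of $G_t=G$ is induced from the character $\chi_{\eta/t}$ of $\exp\pg_\sigma$. By (E4) and \eqref{boundary}, it is a direct integral of representations $\pi_{\Oc'}$ with $t\Oc'\subseteq\partial\Oc$. Likewise $\rho_{0,\sigma}$ is a direct integral of characters belonging to $\sigma\subseteq\partial\Oc$. In both cases $\rho_{t,\sigma}(\ev_ta)=0$. By Step~2 we obtain
$$\Phi(\Ac(U))\subseteq\Cc_M .$$

\emph{Step 4: identification of $\Cc_M$.}
Send $(x,t,m)\in\gg\times[0,1]\times M$ to $((\exp tx)m,m,t)$ if $t>0$, and to the tangent vector $x\cdot m\in T_mM$ if $t=0$. This is a groupoid homomorphism and a surjective submersion onto the tangent groupoid of $M$, and its kernel is the part of $\Pc$ over $M$. So the restriction of $\Hc$ to $[0,1]\times M$ is that tangent groupoid. Choose a smooth section $\theta\colon M\to G$ of $g\mapsto g\sigma_0$, and for $t>0$ put
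$$c(x,t,m):=\exp\Bigl(\frac{\ie}{t}\bigl\langle\ell,\log\bigl(\theta((\exp tx)m)^{-1}(\exp tx)\,\theta(m)\bigr)\bigr\rangle\Bigr).$$
The argument of the logarithm belongs to $P$, is smooth in $(x,t,m)$, and is the identity for $t=0$. Hence $c$ extends continuously to $t=0$. It is a homomorphism to $\TT$ that agrees with $\chi$ on $\Pc$. The twist is therefore trivial over $[0,1]\times M$, and $\Cc_M\simeq\Tc_d$.

Finally we examine the $C[0,1]$-linear map $\Phi\colon\Ac(U)\to\Cc_M$ in each fibre. For $t>0$ the fibre of $\Cc_M$ is $\Kc(L^2(M))$, and the map is $\pi_{\Oc/t}\circ\ev_t$. This is a nonzero irreducible representation of $\Ac(U)$, so it is onto. The fibre at $0$ is commutative, and its characters are the pairs $(\sigma,\eta)$ with $\eta\in\sigma\in M$, that is, the points $\eta\in\Oc$. There the map is $a\mapsto(\ev_0a)|_\Oc$, which is onto by the Stone--Weierstrass theorem. A $C[0,1]$-linear homomorphism that is onto in every fibre is onto. Its kernel consists of the elements annihilated by $\Psi^{-1}(\Oc)$, so it equals $\Ac(U\setminus\Oc)$. Thus $\Ac(\Oc)\simeq\Cc_M\simeq\Tc_d$.
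\end{proof}

\begin{lemma}\label{acyclic}
Let $A$ be a $C^*$-algebra with a continuous map $\Prim A\to\gg^*/G$. If $K_*(A(\Oc))=0$ for every orbit $\Oc$, then $K_*(A(\Omega))=0$ for every invariant locally closed set $\Omega$.
\end{lemma}

\begin{proof}
We first recall why a $C([0,1]^k)$-algebra $B$ has zero $K$-theory if all its fibres do. By induction, using one coordinate at a time, we may assume $k=1$. If a closed interval $I$ is cut into two closed halves $I'$ and $I''$, then the Mayer--Vietoris sequence gives $K_*(B|_I)\simeq K_*(B|_{I'})\oplus K_*(B|_{I''})$. A nonzero class would therefore remain nonzero on a sequence of intervals shrinking to a point. The fibre at that point is the inductive limit of the corresponding quotients of $B$, so this contradicts the continuity of $K$-theory.

By Zorn's lemma and continuity again, there is a maximal relatively open invariant set $W_0\subseteq\Omega$ with $K_*(A(W_0))=0$. If $W_0\neq\Omega$, choose $W\subseteq\Omega\setminus W_0$ as in Lemma~\ref{baire} and embed $q(W)$ in a cube $[0,1]^k$. Then $A(W)$ is a $C([0,1]^k)$-algebra whose nonzero fibres have the form $A(\Oc)$. Hence $K_*(A(W))=0$, and \eqref{ses} gives $K_*(A(W_0\cup W))=0$. This contradicts the maximality of $W_0$.
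\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmK}]
For $i=0,1$ let $A_i\subseteq\Ac$ be the kernel of $\ev_i$, equipped with the restriction of $\Psi$. Then $A_i(\Omega)$ is the kernel of $\ev_i$ in \eqref{zigzag}. Proposition~\ref{oneorbit} and the properties of $\Tc_d$ show that $K_*(A_i(\Oc))=0$ for every orbit. By Lemma~\ref{acyclic}, both maps in \eqref{zigzag} induce isomorphisms in $K$-theory. We put $\kappa_\Omega:=(\ev_1)_*(\ev_0)_*^{-1}$. The last assertion follows from the naturality of the six-term sequence.
\end{proof}

\begin{remark}
A morphism in $E$-theory over a second countable space is invertible if it is invertible over every open subset \cite{DM12}. The algebras in \eqref{zigzag} are separable and type I, so they satisfy the universal coefficient theorem. The proof above therefore shows that $C_0(\gg^*)$ and $C^*(G)$ are equivalent in $E$-theory over $\widehat G$.
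\end{remark}

\section{Continuous-trace subquotients have zero Dixmier--Douady invariant}\label{sect4}

In this section $\Omega\subseteq\gg^*$ is invariant and locally closed, $S:=q(\Omega)$, and $B:=C^*(G)(\Omega)$. We write $\Oc_s$ for the orbit $s\in S$ viewed as a subset of $\Omega$. If $S$ is Hausdorff, then $B$ is a continuous field of elementary $C^*$-algebras over the locally compact space $S$. In that case, for compact $C\subseteq S$ we put $\Omega_C:=q^{-1}(C)$ and $B_C:=C^*(G)(\Omega_C)$. A class in $K_0(B_C)$ has an integer rank at each point of $C$.

Recall that $B$ has continuous trace if and only if $S$ is Hausdorff and, near each point of $S$, some element of $B$ is a field of projections of rank one \cite[4.5.3--4.5.4]{Di77}.

\begin{theorem}\label{thmDD}
Let $G$ be an exponential Lie group. With the above notation, the following assertions are equivalent:
\begin{enumerate}[{\rm(i)}]
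\item\label{dd1} The subquotient $B$ has continuous trace.
\item\label{dd2} The space $S$ is Hausdorff, and every point of $\Omega$ has a transversal that meets each orbit in $\Omega$ at most once.
\item\label{dd3} The space $S$ is Hausdorff, the set $S_0$ of one-point orbits is open and closed in $S$, and $B\simeq C_0(S_0)\oplus C_0(S\setminus S_0,\Kc)$.
\end{enumerate}
In particular, every continuous-trace subquotient of $C^*(G)$ has zero Dixmier--Douady invariant.
\end{theorem}

We need two lemmas. The first one computes ranks of projections by counting intersection points. For nilpotent groups, multiplicities of this kind were studied by Ludwig \cite{Lu90} using characters.

\begin{lemma}\label{count}
Assume that $S$ is Hausdorff. Let $\xi\in\Omega$ and $s_0:=q(\xi)$, and let $T$ be a transversal at $\xi$ so small that $T\cap\Omega$ is compact. Let $p\in B$ be a field of projections near $s_0$, with $\rank p(s_0)=1$. Then for all $s$ in a neighbourhood of $s_0$ we have
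$$\dim\Oc_s=\dim\Oc_{s_0}\qquad\text{and}\qquad\rank p(s)=\#(T\cap\Oc_s)\geq1 .$$
\end{lemma}

Such an element $p$ always exists, by functional calculus applied to a self-adjoint lift of a projection of rank one.

\begin{proof}
Put $2d:=\dim\Oc_{s_0}=\dim\vg$. The set $q((T\setminus T^\circ)\cap\Omega)$ is compact, hence closed in $S$, and it does not contain $s_0$. Choose a compact neighbourhood $C$ of $s_0$ that is disjoint from it and is contained in the open set $q(T^\circ\cap\Omega)$. Then $T_C:=T\cap\Omega_C$ is a compact subset of $T^\circ$ that maps onto $C$.

Let $s\in C$. Near each of its points, the compact set $T\cap\Oc_s$ is defined in $\Oc_s$ by the $2d$ equations $\langle\eta-\xi,x\rangle=0$, with $x$ in a basis of $\vg$. The matrix of Poisson brackets of these functions is the matrix of $\omega_\eta|_\vg$, which is invertible. So $T\cap\Oc_s$ is a nonempty compact symplectic submanifold of $\Oc_s$, without boundary and of codimension $2d$. The symplectic form of $\Oc_s$ is exact by (E1). By Stokes' theorem, $T\cap\Oc_s$ has dimension zero. It is thus a finite set, with $n(s)\geq1$ elements, and $\dim\Oc_s=2d$.

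By \eqref{chart}, $V\times T_C$ is an open subset of $\Omega_C$. Orient $V$ by $\omega_\xi$. Since $T_C$ is compact, the Bott class of $V$ pulls back to $K^0(V\times T_C)$. Let $u\in K^0(\Omega_C)$ be its extension by zero. The restriction of $u$ to $\Oc_s$ is the sum of the images of the Bott class under the open embeddings
$$V\to\Oc_s,\qquad x\mapsto(\exp x)\eta\qquad(\eta\in T\cap\Oc_s).$$
At $x=0$ such an embedding pulls the symplectic form back to $\omega_\eta|_\vg$. As $T$ is connected, this form defines the same orientation as $\omega_\xi|_\vg$. All the embeddings thus preserve orientation, and
\begin{equation}\label{mult}
u|_{\Oc_s}\text{ is $n(s)$ times a generator of }K^0(\Oc_s)\simeq\ZZ .
\end{equation}

By Theorem~\ref{thmK}, applied to the closed subsets $\Oc_s$ of $\Omega_C$, the class $\kappa_{\Omega_C}(u)\in K_0(B_C)$ has rank $\pm n(s)$ at $s$. Since $n(s_0)=1$, it agrees with $\pm[p]$ in the fibre at $s_0$. By continuity of $K$-theory, the two classes agree over a smaller compact neighbourhood of $s_0$. On that neighbourhood $\rank p(s)=n(s)$.
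\end{proof}

For compact spaces the next lemma is a familiar fact of twisted $K$-theory, cf.\ \cite{AS06}. We include a proof because a class in $H^3(S,\ZZ)$ can vanish on all compact subsets without being zero.

\begin{lemma}\label{det}
Let $B$ be any separable continuous-trace $C^*$-algebra with spectrum $S$. Suppose that for all compact sets $C\subseteq S$ we are given classes $x_C\in K_0(B|_C)$ that have rank one at every point and are compatible with restriction. Then the Dixmier--Douady invariant of $B$ is zero.
\end{lemma}

\begin{proof}
We may assume that $B$ is stable. It is then the algebra of sections of the bundle with fibre $\Kc$ associated to a principal $PU(\ell^2)$-bundle $\Qc\to S$, and its invariant is the obstruction to lifting $\Qc$ to a principal $U(\ell^2)$-bundle \cite{RW98}.

Let $\Zc_k$ be the space of projections $p\in M_k(\Kc+\CC1)$ such that $[p]-[p_0]=1$ in $K_0(\Kc)=\ZZ$, where $p_0$ is the scalar part of $p$. Multiplication by $p$ is a Fredholm operator $F_p$ from the range of $p_0$ to the range of $p$, and $\dim\Coker F_p-\dim\Ker F_p=1$. The determinant lines
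$$\det(\Coker F_p)\otimes\det(\Ker F_p)^*$$
form a $U(\ell^2)$-equivariant line bundle over $\Zc_k$. A scalar $z\in\TT$ acts on it as multiplication by $z$, because the difference of the dimensions is one.

The class $x_C$ is represented by a $PU(\ell^2)$-equivariant map $\Qc|_C\to\Zc_k$ for some $k$. Pulling back the circle bundle of the determinant line, we obtain a lift of $\Qc|_C$ to a principal $U(\ell^2)$-bundle. Up to isomorphism of lifts, it is unchanged by homotopy and by adding scalar projections, so it depends only on $x_C$.

Exhaust $S$ by compact sets $C_j$, each contained in the interior of the next. By hypothesis, the lift over $C_{j+1}$ restricts to a lift isomorphic to the one over $C_j$. Choosing these isomorphisms successively, we glue the lifts to a lift over $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDD}]
``\eqref{dd1}$\Leftrightarrow$\eqref{dd2}''
Both conditions imply that $S$ is Hausdorff. By Lemma~\ref{count}, a field of projections of rank one exists near $q(\xi)$ if and only if a small transversal at $\xi$ meets each orbit $s\in S$ near $q(\xi)$ exactly once. After shrinking the transversal, this is the condition in \eqref{dd2}.

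``\eqref{dd2}$\Rightarrow$\eqref{dd3}''
By Lemma~\ref{count} the dimension of the orbits is locally constant on $S$, so $S_0$ is open and closed. In the proof of that lemma, the map $T_C\to C$ is now a homeomorphism. Thus each $\xi\in\Omega$ has a neighbourhood of the form $V\times C$ on which $q$ is the second projection. Moreover, $S$ is a metrizable space covered by countably many compact sets that embed in $\gg^*$, so it has finite covering dimension.

We use Michael's selection theorem \cite[Thm.~1.2]{Mi56} in the following form. Consider a lower semicontinuous map from a paracompact space of finite covering dimension to the nonempty closed subsets of a completely metrizable space. If its values are contractible and form an equi-locally $n$-connected family for every $n$, then it has a continuous selection. The map $s\mapsto\Oc_s\subseteq\Omega$ is lower semicontinuous since $q$ is open, and its values are contractible by (E1). The local condition holds because each point of $\Omega$ has arbitrarily small neighbourhoods $V\times C$, and these meet every orbit in a ball or not at all. We obtain a continuous section $\eta\colon S\to\Omega$ of $q$.

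Let $\Vc_s$ be the orthogonal complement of $\gg(\eta(s))$ in $\gg$. These spaces, with the forms $\omega_{\eta(s)}$, make up a symplectic vector bundle $\Vc\to S$. Choose a compatible complex structure on it, and consider the map
$$\Vc\to\Omega,\qquad(s,x)\mapsto(\exp x)\eta(s).$$
In the chart $V\times C$ at $\eta(s_0)$ it has the form $(s,x)\mapsto(F_s(x),s)$. The derivative of $F_s$ is continuous in $(s,x)$ and invertible at $(s_0,0)$. By the inverse function theorem with parameters, our map is an open embedding on the bundle of balls $\{|x|<\varepsilon(s)\}$, for a suitable continuous function $\varepsilon>0$. After a radial reparametrization we have an open embedding $\Vc\hookrightarrow\Omega$ over $S$.

For compact $C\subseteq S$, let $u_C\in K^0(\Omega_C)$ be the extension by zero of the Thom class of the complex bundle $\Vc|_C$. These classes are compatible with restriction, and they restrict to a generator on every orbit. By Theorem~\ref{thmK}, the classes $\kappa_{\Omega_C}(u_C)\in K_0(B_C)$ are compatible with restriction and have rank $\pm1$ everywhere. The rank is locally constant, since $B$ has continuous trace. We change the sign over the open and closed set where it is $-1$. Lemma~\ref{det} then shows that the Dixmier--Douady invariant of $B$ vanishes.

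Hence $B$ is the algebra of compact operators of a separable continuous field of Hilbert spaces over $S$. The fibres have dimension one over $S_0$ and infinite dimension elsewhere. Since $S$ is finite-dimensional, the field is trivial over $S\setminus S_0$ by \cite[10.8.7]{Di77}, and \eqref{dd3} follows.

The implication ``\eqref{dd3}$\Rightarrow$\eqref{dd1}'' is immediate.
\end{proof}

The following result was proved for completely solvable groups in \cite{BB24}.

\begin{corollary}\label{series}
For every exponential Lie group $G$ there are finitely many closed ideals $\{0\}=J_0\subseteq\dots\subseteq J_r=C^*(G)$ such that $J_j/J_{j-1}\simeq C_0(S_j,\Kc(H_j))$ for suitable locally compact Hausdorff spaces $S_j$ and Hilbert spaces $H_j$.
\end{corollary}

\begin{proof}
Currey \cite{Cu92} constructs a finite partition of $\gg^*$ into invariant sets $\Omega_j$ such that every union $\Omega_1\cup\dots\cup\Omega_j$ is open, $q(\Omega_j)$ is homeomorphic to a cross-section in $\Omega_j$, and $\Omega_j\to q(\Omega_j)$ is a locally trivial bundle. In a locally trivial bundle, a class that restricts to a generator on one orbit does so on the nearby orbits. Thus $n(s)=1$ near $s_0$ in \eqref{mult}, and each $\Omega_j$ satisfies condition \eqref{dd2} of Theorem~\ref{thmDD}. Condition \eqref{dd3} gives the assertion.
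\end{proof}

\section{Square-integrable representations of solvable Lie groups}\label{sect5}

Let now $G$ be any solvable Lie group, possibly not of type I. Fix an ideal $\eg\supseteq[\gg,\gg]$ whose group $E$ is exponential, for instance $\eg=[\gg,\gg]$. We call a set $\Omega\subseteq\gg^*$ \emph{saturated} if it is $G$-invariant and $\Omega+\eg^\perp=\Omega$. If $\Omega$ is saturated and open, we let $C^*(G)(\Omega)$ be the closed ideal generated by the $G$-invariant ideal $C^*(E)(\Omega|_\eg)$, which acts on $C^*(G)$ by multipliers. Taking quotients, we define $C^*(G)(\Omega)$ for saturated locally closed sets.

\begin{proposition}\label{solvable}
The conclusions of Theorem~\ref{thmK} hold for every solvable Lie group, provided that $\Omega$ and $W$ are saturated.
\end{proposition}

\begin{proof}
Choose ideals $\eg=\gg_0\subseteq\dots\subseteq\gg_r=\gg$ with $\gg_j=\gg_{j-1}\rtimes\RR x_j$, and let $\Ac_j$ be their deformation algebras, as in Subsection~\ref{deform}. Then $\Ac_j=\Ac_{j-1}\rtimes\RR$, where $s\in\RR$ acts on the fibre at $t>0$ through conjugation by $\exp(stx_j)$, and acts trivially at $t=0$.

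For open saturated $\Omega$, these automorphisms preserve $\Ac_0(\Omega|_\eg)$, because the Kirillov--Bernat map of $E$ is equivariant under automorphisms. They therefore preserve the ideals generated by it in the algebras $\Ac_j$. Taking successive crossed products, we obtain for each saturated locally closed $\Omega$ a subquotient
$$\Ac(\Omega):=\Ac_0(\Omega|_\eg)\rtimes\RR\rtimes\dots\rtimes\RR$$
of $\Ac=\Ac_r$. Its fibres are $C_0(\Omega)$ at $0$ and $C^*(G)(\Omega/t)$ at $t>0$. Connes' Thom isomorphism $K_*(A\rtimes\RR)\simeq K_{*+1}(A)$ is natural for equivariant homomorphisms \cite{Co81}. Hence the evaluations at $0$ and $1$ remain isomorphisms in $K$-theory at every step, and we conclude as in the proof of Theorem~\ref{thmK}.
\end{proof}

Suppose that $\dim\gg=2n$, and let $\Pf(\xi)$ be the Pfaffian of $\omega_\xi$ in the basis $(e_j)$. Let $\gamma_1,\dots,\gamma_{2n}$ be anticommuting self-adjoint unitaries on $\Sp:=\CC^{2^n}$, and grade $\Sp$ by $\Gamma:=\ie^n\gamma_1\cdots\gamma_{2n}$. We consider the invariant elliptic operators
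$$D_\xi:=\sum_j\gamma_j\otimes(-\ie e_j-\langle\xi,e_j\rangle)\qquad(\xi\in\gg^*)$$
on $G$. Similar families are used for compact groups in \cite{FHT13}.

The operators $tD_{\xi/t}$ form an elliptic operator $\mathbf D$ on $\GG$, whose value at $t=0$ is the function $\eta\mapsto\sum_j\langle\eta-\xi,e_j\rangle\gamma_j$ on $\gg^*$. A symmetric elliptic differential operator of positive order on a Lie groupoid with compact base is regular and essentially self-adjoint over the groupoid $C^*$-algebra, and has compact resolvent \cite{Va06}. Thus $\mathbf D$ has an index in $K_0(\Ac)$, whose value at $0$ is the Bott class. By Proposition~\ref{solvable} for $\Omega=\gg^*$, the index $\beta$ of $D_\xi$ generates $K_0(C^*(G))\simeq\ZZ$. It does not depend on $\xi$, since changing $\xi$ is a bounded perturbation.

\begin{theorem}\label{thmsq}
Let $\pi$ be a square-integrable factor representation of a solvable Lie group $G$, and let $\Oc$ be its coadjoint quasi-orbit. Let $I_\pi$ be the simple ideal of $C^*(G)$ that corresponds to the isolated point $\Ker\pi$.
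\begin{enumerate}[{\rm(i)}]
\item\label{sq1} We have $K_*(I_\pi)\simeq K^*(\Oc)$, and the map $K_*(I_\pi)\to K_*(C^*(G))$ corresponds to the extension by zero $K^*(\Oc)\to K^*(\gg^*)$.
\item\label{sq2} Assume that $\pi$ is irreducible, let $p_\pi\in I_\pi$ be a minimal projection, and let $\xi\in\Oc$. For large $r>0$, the operator $D_{r\xi}$ is invertible modulo $I_\pi$, and the kernel of $\pi(D_{r\xi})$ has dimension one. Moreover,
$$[p_\pi]=\sgn\Pf(\xi)\cdot\beta\qquad\text{in }K_0(C^*(G)).$$
\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{sq1} Take $\eg=[\gg,\gg]$. By \cite[Thm.~3.1 and Lemma~3.4]{BB21}, the set $\Oc$ is open and saturated, and $\Ker\pi$ is the only primitive ideal lying over $\Oc$ in the Puk\'anszky correspondence. If a factor representation has its kernel over the quasi-orbit of $\eta\in\gg^*$, then the support of its restriction to $E$ is the closure of the $G$-orbit of the Kirillov representation attached to $\eta|_\eg$; see \cite[proof of Thm.~5.7]{BB21}. Such a representation is therefore nonzero on $C^*(G)(\Oc)$ exactly when $\eta\in\Oc$. Hence $I_\pi=C^*(G)(\Oc)$, and Proposition~\ref{solvable} applies.

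\eqref{sq2} Here $\pi$ identifies $I_\pi$ with the compact operators, and $\Oc$ is an open orbit by \cite[Cor.~5.6]{BB21}. It is thus a connected component of $\{\Pf\neq0\}$, so $\Oc/t=\Oc$ for $t>0$. The image of $(1+\mathbf D^2)^{-1}$ in $\End(\Sp)\otimes(\Ac/\Ac(\Oc))$ has norm less than $1$ in the fibre at $0$, since $\xi$ is an interior point of $\Oc$. By upper semicontinuity the same holds for small $t$. So $D_{r\xi}$ is invertible modulo $I_\pi$ for large $r$. It follows that $\beta=m[p_\pi]$, where $m$ is the graded Fredholm index of $\pi(D_{r\xi})$. Since $\beta$ is a generator, $m=\pm1$.

It remains to show that $\Gamma=\sgn\Pf(\xi)$ on the kernel of $\pi(D_{r\xi})$. We use an estimate of the kind familiar for high powers of a positive line bundle \cite{MM02}. Applying the same rotation to the $e_j$ and the $\gamma_j$, we may assume that $\omega_\xi=\sum_{j=1}^n\mu_j\,e_{2j-1}^*\wedge e_{2j}^*$. Put
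$$Q_j:=-\ie\,\de\pi(e_j)-r\langle\xi,e_j\rangle,\qquad\Gamma_j:=\ie\gamma_{2j-1}\gamma_{2j},$$
and let $\mu:=\sum_j|\mu_j|$ and $\mu_0:=\min_j|\mu_j|>0$. If $c_{jk}^l$ are the structure constants, then $[Q_j,Q_k]=-\ie r\omega_\xi(e_j,e_k)-\ie\sum_lc_{jk}^lQ_l$. Hence
$$\pi(D_{r\xi})^2=\sum_jQ_j^2-r\sum_j\mu_j\Gamma_j+\sum_lb_lQ_l,$$
with matrices $b_l$ independent of $r$. The $\Gamma_j$ are commuting self-adjoint involutions with product $\Gamma$. On the subspace where $\Gamma=-\sgn\Pf(\xi)$ we therefore have $\sum_j\mu_j\Gamma_j\leq\mu-2\mu_0$.

Let $v$ be a smooth unit vector in that subspace, and put $a:=(\sum_j\|Q_jv\|^2)^{1/2}$. We have $|([Q_{2j-1},Q_{2j}]v\mid v)|\leq\|Q_{2j-1}v\|^2+\|Q_{2j}v\|^2$. Together with the preceding formulas, this gives
$$a^2\geq r\mu-ca,\qquad\|\pi(D_{r\xi})v\|^2\geq a^2-ca-r\mu+2r\mu_0,$$
where $c$ is independent of $r$ and $v$. The first inequality implies $a\geq\sqrt{r\mu}-c$. For large $r$, the second one then yields $\|\pi(D_{r\xi})v\|^2\geq2r\mu_0-3c\sqrt{r\mu}>0$. As the smooth vectors form a core, $\Gamma=\sgn\Pf(\xi)$ on the kernel. So the kernel has dimension one and $m=\sgn\Pf(\xi)$.
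\end{proof}

It was shown in \cite{BB23} that stable finiteness of $C^*(G)$ behaves differently when $\dim G$ is divisible by $4$. For groups with open orbits this is explained by the identity $\Pf(-\xi)=(-1)^n\Pf(\xi)$ and the following criterion.

\begin{corollary}\label{finite}
Let $G$ be an exponential Lie group with an open coadjoint orbit, and let $I$ be the sum of the ideals $I_\pi$ of its square-integrable irreducible representations. Then $C^*(G)$ is stably finite if and only if $\Pf$ does not change sign on $\gg^*$ and, for all $k$, every projection of $M_k(C^*(G))$ lies in $M_k(I)$.
\end{corollary}

\begin{proof}
Stable finiteness, understood for the unitization, means that no nonzero projection over $C^*(G)$ has zero class in $K_0$. By Theorem~\ref{thmsq} the two conditions are sufficient. If $\Pf$ changes sign, then some projection $p_\pi\oplus p_{\pi'}$ has class zero.

Now let $p\in M_k(C^*(G))\setminus M_k(I)$ be a projection. The open orbits are finite in number and have dense union, so the direct sum of their representations is faithful. Hence $\pi(p)$ has infinite rank for one of them. Since $[p_\pi]$ generates $K_0$, adding or removing finitely many minimal projections over $I_\pi$ turns $p$ into a nonzero projection of class zero.
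\end{proof}

\section{Examples}\label{sect6}

The first example shows that condition \eqref{dd2} of Theorem~\ref{thmDD} cannot be replaced by the existence of a continuous cross-section. The other two concern groups considered in \cite{BB21}.

\begin{example}
Let $G=\RR^4\rtimes\RR$ be the threadlike nilpotent group of dimension five; compare \cite{Lu90}. We view the points of $\gg^*$ as pairs $(f,a)$, where $f$ is a real polynomial of degree at most three and $a\in\RR$. For nonconstant $f$, the orbit $\Oc(f)$ consists of all pairs whose first entry is a translate of $f$.

Put $f_\varepsilon(x):=\varepsilon^2x^3-x$ for $0<\varepsilon\leq1$. The limit orbits of $\Oc(f_\varepsilon)$ as $\varepsilon\to0$ are $\Oc(-x)$ and $\Oc(2x)$, and we have
$$f_\varepsilon(x\pm1/\varepsilon)=\varepsilon^2x^3\pm3\varepsilon x^2+2x .$$
The set $\Omega:=\Oc(2x)\cup\bigcup_\varepsilon\Oc(f_\varepsilon)$ is locally closed and $q(\Omega)\simeq[0,1]$. Either choice of sign in the formula gives a continuous cross-section. A small transversal at $(2x,0)$ inside $\{f(0)=0,\ a=0\}$ meets $\Oc(f_\varepsilon)$ twice when $\varepsilon$ is small. By Lemma~\ref{count}, a projection of rank one at $\varepsilon=0$ has rank two nearby, so $C^*(G)(\Omega)$ does not have continuous trace.
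\end{example}

\begin{example}
Let $G$ be a solvable Lie group of dimension $2n$ that has an open coadjoint orbit and a nilradical of codimension one. By \cite[Lemma~6.7]{BB21}, the nilradical has a one-dimensional centre $\RR z$ and flat generic orbits. Expanding the Pfaffian along $z$, we find $\Pf(\xi)=c\langle\xi,z\rangle^n$ with $c\neq0$. So there are two square-integrable irreducible representations $\pi_\pm$, one for each half-space $\pm\langle\xi,z\rangle>0$. By Theorem~\ref{thmsq}, each of them gives a generator of $K_0(C^*(G))$, and $[p_{\pi_-}]=(-1)^n[p_{\pi_+}]$.
\end{example}

\begin{example}
The groups $\CC^n\rtimes\RR^k$ of \cite[Ex.~7.3]{BB21} have a square-integrable factor representation $\pi$ that is not type I. Its quasi-orbit is $(\CC^\times)^n\times\RR^k\simeq\TT^n\times\RR^{n+k}$. Theorem~\ref{thmsq} gives $K_0(I_\pi)\simeq K_1(I_\pi)\simeq\ZZ^{2^{n-1}}$.
\end{example}

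\end{document}
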